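\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage[letterpaper,centering]{geometry}
\usepackage{lmodern,mathrsfs,amsmath,amssymb,enumerate}
\usepackage[pdfborder={0 0 0}]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ithm}{Theorem}
\renewcommand{\theithm}{\Alph{ithm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{fact}[thm]{Fact}
\numberwithin{equation}{section}

\newcommand{\bA}{\mathbf A}
\newcommand{\bC}{\mathbf C}
\newcommand{\bP}{\mathbf P}
\newcommand{\bQ}{\mathbf Q}
\newcommand{\bR}{\mathbf R}
\newcommand{\bZ}{\mathbf Z}
\newcommand{\sA}{\mathscr A}
\newcommand{\sO}{\mathscr O}
\newcommand{\sR}{\mathscr R}
\newcommand{\sU}{\mathscr U}
\newcommand{\sW}{\mathscr W}
\newcommand{\sX}{\mathscr X}
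\newcommand{\sY}{\mathscr Y}
\newcommand{\sZ}{\mathscr Z}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fX}{\mathfrak X}
\newcommand{\alg}{\mathrm{alg}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\Def}{\mathrm{Def}}
\newcommand{\spe}{\mathrm{sp}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Hdg}{\mathrm{Hdg}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Mbar}{\overline{\mathscr M}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}

\title[The real integral Hodge conjecture over non-archimedean fields]{On the real integral Hodge conjecture over non-archimedean real closed fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over a non-archimedean real closed field, the real integral Hodge conjecture for $1$-cycles can fail for rationally connected varieties with a real point. We determine the exact extent of this failure: a class in the first homology group of the real locus is algebraic if and only if its specialisation to the special fibre of a polystable model is algebraic. Over the reals, this decides which loops in a degenerating family of rationally connected varieties are homologous to algebraic curves of bounded degree. For threefolds over real Puiseux series, it leads to a Hodge-theoretic formula for the third unramified cohomology group.
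\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a projective variety over a real closed field $R$. The real loci of the algebraic curves lying on $X$ span a subgroup of the first semi-algebraic homology group of $X(R)$, introduced for $R=\bR$ by Borel and Haefliger \cite{BH}. This article is about the quotient
\[
\Def(X)=H_1(X(R),\bZ/2\bZ)\big/H_1^\alg(X(R),\bZ/2\bZ).
\]

Benoist and Wittenberg \cite{BW1} made its computation part of a general problem, the real integral Hodge conjecture, and asked whether this conjecture holds for $1$-cycles on rationally connected varieties over $\bR$ (\cite[Question~2.16]{BW1}). When $X$ is smooth and rationally connected and has an $R$-point, the defect of their conjecture is precisely $\Def(X)$. This follows from \cite[Proposition~3.14]{BW1} and from the complex integral Hodge conjecture, due in this case to Voisin \cite{Voi} for threefolds and to Hu and Wu \cite{HW} in general. Their question has recently been answered by Wu \cite{Wu}: one has $\Def(X)=0$ if $R=\bR$, and hence if $R$ is archimedean.

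The remaining real closed fields matter even if one is only interested in $\bR$, because they govern the degrees of the curves needed to represent a given class as $X$ varies. Over these fields, the picture is different. The group $\Def(X)$ still vanishes for geometrically rational surfaces \cite[Theorem~3.16]{BW1} and in a few other cases, but it can be non-zero for rationally connected threefolds \cite[\S9]{BW2}. We know of no earlier description of it, even a conjectural one. Our aim is to provide such a description, in all dimensions.

As $\Def(X)$ is insensitive to extensions of real closed fields, we may assume that $R$ has finite transcendence degree over $\bQ$. If it is not archimedean, it then has a convex valuation ring $\fo$ of rank one, whose residue field $k$ is real closed. A projective model $\sX$ of $X$ over $\fo$ gives rise to a specialisation map
\[
\spe:H_1(X(R),\bZ/2\bZ)\to H_1(\sX_k(k),\bZ/2\bZ),
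\]
which is easily seen to preserve algebraic classes. Our main result is that for rationally connected varieties, there is no other obstruction to algebraicity.

\begin{ithm}[see Theorem~\ref{th:main}]\label{th:A}
Let $X$ be a smooth, projective and rationally connected variety over $R$, with a polystable model $\sX$. A class $\alpha\in H_1(X(R),\bZ/2\bZ)$ is algebraic if and only if $\spe(\alpha)$ is algebraic. In other words, specialisation induces an injection
\[
\Def(X)\hookrightarrow \Def(\sX_k).
\]
\end{ithm}

Polystable models (Definition~\ref{def:poly}) always exist after a birational modification of $X$, which does not change $\Def(X)$ (Proposition~\ref{prop:models}). Theorem~\ref{th:A} therefore covers all rationally connected varieties to which the theorem of Wu does not apply.

The closest earlier results are the specialisation theorems of Koll\'ar \cite{Kol04} for zero-cycles and of Koll\'ar and Tian \cite{KT} for $1$-cycles, which concern smooth models. In our situation, the components of $\sX_k$ need not be rationally connected, the curves that they contain need not lift, and $\spe$ has a kernel. Theorem~\ref{th:A} asserts, in particular, that this kernel consists of algebraic classes.

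To state the consequences over $\bR$, we consider a \emph{semistable degeneration}. By this we mean a flat projective morphism $\fX\to B$ from a smooth real variety to a smooth real curve, together with a local parameter $t$ at a point $0\in B(\bR)$, such that $\fX_0=\bigcup D_i$ is a reduced divisor with strict normal crossings. The groups $H_1(\fX_t(\bR),\bZ/2\bZ)$ for $0<t\ll1$ can be identified with one another. They can also be identified with $H_1(X(R),\bZ/2\bZ)$, where $X$ is the fibre over the field $R$ of algebraic real Puiseux series in $t$.

\begin{ithm}[see Theorem~\ref{th:degree}]\label{th:B}
In a semistable degeneration of rationally connected varieties, a class $\alpha\in H_1(\fX_t(\bR),\bZ/2\bZ)$ is represented by real algebraic curves of bounded degree as $t\to0^+$ if and only if its limit in $H_1(\fX_0(\bR),\bZ/2\bZ)$ is algebraic.
\end{ithm}

For threefolds, the answer can be expressed in terms of topology and Hodge theory alone. Let $H_1^{\Hdg}(D_i(\bR))\subseteq H_1(D_i(\bR),\bZ/2\bZ)$ denote the image of the group of equivariant Hodge classes $\Hdg^4_G(D_i(\bC),\bZ(2))_0$ defined in \cite[\S2.2]{BW1}. Let $H^3_\nr(X,\bQ/\bZ(2))_0$ be the group of unramified classes that vanish at all real points.

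\begin{ithm}[see Theorem~\ref{th:threefolds}]\label{th:C}
For a semistable degeneration of rationally connected threefolds with $X(R)\neq\varnothing$, both $\Def(X)$ and $H^3_\nr(X,\bQ/\bZ(2))_0$ are isomorphic to the image of the specialisation map
\[
H_1(\fX_t(\bR),\bZ/2\bZ)\to H_1(\fX_0(\bR),\bZ/2\bZ)\Big/\sum_i \operatorname{Im} H_1^{\Hdg}(D_i(\bR)).
\]
\end{ithm}

In higher dimensions, one cannot avoid referring to the algebraic classes of arbitrary varieties over the residue field.

\begin{ithm}[see Theorem~\ref{th:universal}]\label{th:D}
For any smooth projective variety $Y$ over $k$, there is a smooth, projective and geometrically rational variety $X$ over $R$ with $\Def(X)\simeq\Def(Y)$.
\end{ithm}

The proof of Theorem~\ref{th:A} cannot use the tools that serve over $\bR$, such as the Stone--Weierstrass theorem or holomorphic approximation. We work instead with a field $L$ of germs of algebraic functions along the boundary of the non-archimedean open unit disc. This field has two orderings, so that a rational equivalence between zero-cycles of $X_L$ gives rise to two real $1$-chains. We first show that when these chains are cycles, their sum is an algebraic class. To do so, we graft the rational equivalence into an algebraic curve, above an annulus, by rigid analytic patching. The second half of the proof is dual. From a double cover of $X(R)$ that is orthogonal to all algebraic curves, we extract local symbols attached to the points of $X(L)$. These obey a reciprocity law, which allows us to extend the cover across the special fibre.

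We borrow the smoothing of combs from \cite{Kol96,GHS}, the idea of patching from Galois theory (see \cite{Har}), a degeneration argument from Tian and Zong \cite{TZ}, and the theory of fans from Becker, Br\"ocker and Marshall \cite{BB,Mar}. Theorems~\ref{th:A}, \ref{th:B} and~\ref{th:D} do not depend on the recent preprints \cite{HW,Wu}, while Theorem~\ref{th:C} uses \cite{Wu}. We do not consider the other half of the real integral Hodge conjecture for $1$-cycles, which concerns curves of even genus on varieties without real points.

In \S\ref{sec:sp}, we define the specialisation map and discuss polystable models. A preliminary result on zero-cycles is proved in \S\ref{sec:zero}. The two halves of the proof of Theorem~\ref{th:A} occupy \S\ref{sec:surgery} and \S\ref{sec:covers}, and the applications are collected in \S\ref{sec:applications}.

\section{Specialisation of real homology}\label{sec:sp}

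Throughout, $R$ is a real closed field and $\fo\subset R$ is a convex valuation ring of rank one, with maximal ideal $\fm$ and residue field $k$. We fix a field of representatives $k\subset\fo$. We write $\|\cdot\|$ for a non-archimedean absolute value defining $\fo$, and reserve $|\cdot|$ for the absolute value attached to an ordering. From now on, homology and cohomology have coefficients in $\bZ/2\bZ$. Rational connectedness is meant geometrically.

\subsection{Reminders on real spectra}

Unless otherwise stated, a \emph{curve} is smooth and projective, but not necessarily connected. If $Y$ is a projective scheme over a real closed field $F$, the group $H_1^\alg(Y(F))$ is spanned by the classes $f_*[Z(F)]$, where $f:Z\to Y$ is a morphism from a curve. By spreading out and Hardt's triviality theorem \cite[\S9.3]{BCR}, neither $H_1$ nor $H_1^\alg$ changes under an extension of real closed fields.

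\begin{fact}[Witt, Knebusch \cite{Kne}]\label{fact:witt}
Let $Z$ be a curve over $F$ and let $\Sigma\subset Z(F)$ be finite. Any assignment of signs to the semi-algebraic components of $Z(F)\setminus\Sigma$ is realised, outside a finite set, by a rational function.
\end{fact}

We denote by $Y_r$ the real spectrum of a scheme $Y$ (see \cite[Chapter~7]{BCR}, \cite{Sch}). If $Y$ is a variety over $F$, then $H^*(Y_r)=H^*(Y(F))$, and double covers of $Y_r$ are the same as semi-algebraic double covers of $Y(F)$. \'Etale morphisms induce local homeomorphisms of real spectra, and finite morphisms induce closed maps. If a point $\xi$ specialises to $\xi'$, the fibres of a double cover at $\xi$ and at $\xi'$ are canonically identified.

\begin{fact}[see \cite{CC}]\label{fact:CC}
Let $S_0\subseteq S$ be closed subsets of the real spectrum of a ring. If $S_0$ contains all closed points of $S$, then $H^*(S)=H^*(S_0)$.
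\end{fact}

\begin{lem}\label{lem:extension}
Let $S$ be a topological space over $(\Spec\fo)_r$ that is locally isomorphic to an open subset of $(\bA^d_\fo)_r$. Any double cover of the generic fibre of $S$ extends to $S$, uniquely up to a unique isomorphism.
\end{lem}

\begin{proof}
Let $j$ be the inclusion of the generic fibre. We need $\mathrm Rj_*(\bZ/2\bZ)=\bZ/2\bZ$. This is clear for the two-point space $(\Spec\fo)_r$. It follows for $(\bA^d_\fo)_r$ by smooth base change for real spectra \cite[\S16]{Sch}, and it is a local statement.
\end{proof}

\subsection{The specialisation map}

A \emph{model} of a projective variety $X$ over $R$ is a flat projective $\fo$-scheme $\sX$ with generic fibre $X$. The space $\sX_r$ is the real spectrum of a ring, as one sees by removing the quadric $\sum x_i^2=0$. The convex hull of $\fo$ in an ordered extension of $R$ is a valuation ring that dominates $\fo$. By properness, every point of $\sX_r$ therefore specialises to a point of the special fibre. Fact~\ref{fact:CC} now yields a map
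\[
H^1(\sX_k(k))=H^1(\sX_r)\to H^1(X_r)=H^1(X(R)),
\]
whose transpose is $\spe:H_1(X(R))\to H_1(\sX_k(k))$. For a family over a real curve, this is the usual specialisation map.

\begin{prop}\label{prop:easy}
The map $\spe$ sends algebraic classes to algebraic classes.
\end{prop}

\begin{proof}
By functoriality, we may assume that $X$ is integral of dimension $1$, possibly singular, and consider the class $[X(R)]$ given by its normalisation. Then $\sX_k(k)$ is a graph, on which $\spe[X(R)]$ is a $1$-cycle. Let $Z$ be a component of $\sX_k$, of multiplicity $\mu_Z$, and let $z\in Z(k)$ be a general point. Choose $\lambda\in\sO_{\sX,z}$ inducing a local parameter of $Z$. As $\fo$ is henselian, $\Spec(\sO_{\sX,z}/\lambda)$ is a Cartier divisor of $\sX$, finite and flat of degree $\mu_Z$ over $\fo$. Its line bundle defines a double cover of $\sX_r$. This cover takes the value $\mu_Z$ on $[X(R)]$, while its value on a $1$-cycle of $\sX_k(k)$ is the coefficient of that cycle at $z$. Hence $\spe[X(R)]=\sum\mu_Z[Z(k)]$.
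\end{proof}

\subsection{Polystable models}

\begin{defn}\label{def:poly}
A \emph{chart} of a model $\sX$ is an open subset $\sU\subseteq\sX$ endowed with an \'etale morphism to
\[
\sY=\Spec\ \fo[x_1,\dots,x_n]\Big/\Big(\prod_{i\in I_j}x_i-a_j\Big)_{1\leq j\leq m},
\]
where $m\geq0$, the $I_j$ are disjoint nonempty subsets of $\{1,\dots,n\}$ and the $a_j\in\fm$ are positive. We say that $\sX$ is \emph{polystable} if every point of $\sX_k(k)$ lies in a chart.
\end{defn}

Nothing is required at the non-real points. The charts of a polystable model cover $\sX_r$. Given a chart, we set $I=\bigcup I_j$, and we call \emph{sign vector} an element $s\in\{\pm1\}^I$ such that $\prod_{i\in I_j}s_i=1$ for all $j$. The closed subsets
\[
\sU_s=\{s_ix_i\geq0\text{ for all }i\in I\}\subseteq\sU_r
\]
cover $\sU_r$, and they meet one another only in the special fibre.

\begin{lem}\label{lem:orthant}
Each $\sU_s$ satisfies the hypothesis of Lemma~\ref{lem:extension}.
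\end{lem}

\begin{proof}
We may assume that $\sU=\sY$ and, after changing signs, that all $s_i$ are equal to $1$. Pick $i_j\in I_j$. The coordinates $x_i$ for $i\notin I$ and the differences $z_i=x_i-x_{i_j}$ for $i\in I_j\setminus\{i_j\}$ define a finite morphism $\sY\to\bA^{n-m}_\fo$. In a real closed field, an equation $y\prod(y+z_i)=a$ with $a\geq0$ has exactly one solution $y$ for which all factors are non-negative. The closed map $\sY_s\to(\bA^{n-m}_\fo)_r$ is therefore bijective, and hence a homeomorphism.
\end{proof}

\begin{prop}\label{prop:models}
Let $X$ be a smooth, projective and geometrically irreducible variety over $R$. There is a birational morphism $X'\to X$ from a smooth projective variety $X'$ that has a polystable model. It induces an isomorphism $\Def(X')\simeq\Def(X)$.
\end{prop}

\begin{proof}
The variety $X$ comes from the generic fibre of a morphism $\fX\to B$ of projective varieties over $\bQ$, with $\bQ(B)\subset R$. By \cite[Theorem~1.1]{ADK}, after projective birational modifications, this is a toroidal morphism of smooth varieties endowed with strict normal crossings divisors. Let us shrink $B$ around the centre of $\fo$, and choose equations $t_1,\dots,t_m$ of the boundary components through this centre that are positive in $R$.

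According to \cite[Theorem~2.7]{ALT}, any map of conical complexes becomes semistable after a projective subdivision of the target, a passage to lattices of finite index, and a projective subdivision of the resulting source. We apply this to $\fX\to B$. The corresponding base change $B_1\to B$ is obtained by a toric modification and by extracting roots of monomials in the $t_j$. These roots exist in $R$, so that $\Spec\fo\to B$ lifts to $B_1$. We obtain a projective log smooth morphism $\fX_1\to B_1$ of smooth varieties with strict normal crossings boundaries. Semistability means that at each point, the boundary equations of $B_1$ pull back, up to units, to products of disjoint sets of boundary equations of $\fX_1$. After absorbing the units into these equations, log smoothness shows that $\fX_1\times_{B_1}\Spec\fo$ is locally smooth over a scheme of the form $\sY$. Adding coordinates and adjusting signs, we obtain charts.

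A blowing-up with smooth centre induces a surjection on $H_1$, whose kernel is spanned by real lines in the exceptional fibres. By Hironaka's theorem, $H_1(X'(R))\to H_1(X(R))$ is therefore onto, with algebraic kernel. As $\CH_1(X')\to\CH_1(X)$ is onto as well, the last assertion follows.
\end{proof}

\section{Zero-cycles over function fields of curves}\label{sec:zero}

In this section, $X$ is a smooth, projective and rationally connected variety over an algebraically closed field $C$ of characteristic $0$.

\begin{prop}\label{prop:A0}
If $F$ is the function field of a connected curve over $C$, the degree map $\CH_0(X_F)\to\bZ$ is an isomorphism.
\end{prop}

This can be deduced from a theorem on zero-cycles proved in \cite{Wu} by analytic means. We give an algebraic proof, which starts from the degeneration used in \cite{TZ}.

\subsection{Reminders on combs}

We say that a marked stable map to $X$ is \emph{free at} a set of marked points if it is unobstructed and if the evaluation morphism at these points is smooth at this map. A \emph{tooth} is a very free rational curve attached at a smooth point. When $\dim X\geq3$, the following facts are standard.

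\begin{enumerate}[(a)]
\item Attaching enough general teeth to every component of a stable map makes it free at all of its marked points. In genus $g\geq2$, it also makes $\Mbar_g(X)\to\Mbar_g$ smooth at this map (see \cite[\S2]{GHS}).
\item Let $c'$ be free at $S'$ and let $c''$ be free at $S''\sqcup S$. If the points of $S$ are glued to further marked points of $c'$, the resulting map is free at $S'\cup S''$.
\item For $x\in X(C)$, there is a family $W\times\bP^1\to X$ of very free curves sending $0$ to $x$, with $W$ irreducible, whose generic fibre is geometrically irreducible (Koll\'ar \cite[Theorem~3]{Kol03}).
\item Let $E\to H\to M$ be morphisms of irreducible varieties, such that the image of $E$ meets the normal locus of $H$. If $E\to M$ is dominant with geometrically irreducible generic fibre, so is $H\to M$. Indeed, the algebraic closure of $C(M)$ in $C(H)$ embeds into $C(E)$. (This remark is used in the same way in \cite{dJS}.)
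\end{enumerate}
We shall apply (d) to coarse moduli spaces, which are normal at unobstructed points.

\subsection{Proof of Proposition~\ref{prop:A0}}

Replacing $X$ with $X\times\bP^3$, we assume that $\dim X\geq3$. Fix $x\in X(C)$. By a norm argument, it suffices to show that $P=x$ in $\CH_0(X_F)$ for all $F$ and all $P\in X(F)$. Passing to two extensions of coprime degrees, we may assume that $P$ is given by a morphism $f:B\to X$ from a connected curve of genus $g\geq2$. Let us say that a stable map is \emph{of type $f$} if it consists of $f$ and of trees of rational curves, and \emph{of type $x$} if the same holds with the constant map $B\to\{x\}$ instead of $f$.

It is enough to join a map of type $f$ to a map of type $x$ by a connected family of stable maps whose stabilised domains are all isomorphic to $B$. Indeed, such maps lift to stable maps to $B\times X$, uniquely up to $\mathrm{Aut}(B)$. The graph of $f$ is then algebraically equivalent to $B\times\{x\}$ modulo curves contained in fibres of $B\times X\to B$. Algebraically trivial cycle classes form a divisible group, while the kernel of $\CH_0(X_F)\to\bZ$ has finite exponent \cite{BS}. Thus $P=x$.

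By (a), some map of type $f$ lies on an irreducible component $H_1$ of $\Mbar_g(X)$ that surjects onto $\Mbar_g$. Let $n=g+1$. Looking above a stable curve made of two copies of $\bP^1$, we find in $H_1$ a map $c_1\cup c_2$, where $c_1$ and $c_2$ are trees of rational curves glued at $n$ points. We view these as marked points of each $c_i$.

Let $G$ be a copy of $\bP^1$ contracted to $x$, with points $q_0,\dots,q_n$ and with enough teeth to be free at these points. We enlarge each $c_i$ in three steps. First, we attach teeth to all components, so as to make $c_i$ free at its marked points. Next, we attach a tooth passing through $x$, and glue $G$ to it at $q_0$. Finally, we attach $n$ members of the family $W$ of (c) to the contracted component of $G$. By (b), the enlarged $c_i$ is free at its marked points, and $c=c_1\cup c_2$ is unobstructed. Let $H$ be the unique component of $\Mbar_g(X)$ through $c$. Each of the trees that we attached is free at its root. Hence the proper morphism that forgets these trees is flat at $c$, and $c$ lies in an irreducible family that surjects onto $H_1$. It follows that $H$ contains a map of type $f$.

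Let $N_i$ be the component of $\Mbar_{0,n}(X)$ through $c_i$. It is the full inverse image of a component of $\Mbar_{0,0}(X)$, since forgetting the marked points is a flat morphism whose generic fibre above this component is irreducible. We therefore stay in $N_i$ when we move the marked points on $c_i$, or when we vary the $n$ members of $W$. Putting one marked point on each of these members, we deduce from (c) and (d) that $N_i\to X^n$ has a geometrically irreducible generic fibre. Putting the marked points at $q_1,\dots,q_n$ instead, we obtain $c'_i\in N_i$, which is free at its marked points by (b).

Thus $(c_1,c_2)$ and $(c'_1,c'_2)$ both lie on the unique component of $N_1\times_{X^n}N_2$ that dominates $X^n$, so that the unobstructed map $c'=c_1'\cup c_2'$ belongs to $H$. Now $c'$ contracts a subcurve of genus $g$, to which a number $l$ of trees are attached. Varying this subcurve defines a morphism $\Mbar_{g,l}\to H$. In particular, $H$ contains a map of type $x$. Moreover, by (d), the generic fibre of $H\to\Mbar_g$ is geometrically irreducible. By Zariski's connectedness theorem, the fibre of $H$ above $B$ is connected, which completes the proof.\qed

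\section{Surgery above an annulus}\label{sec:surgery}

In this section, $R$ is complete and $X$ is a smooth, projective and rationally connected variety over $R$. We construct all of the algebraic curves needed for Theorem~\ref{th:A}.

\subsection{The field \texorpdfstring{$L$}{L}}

The Gauss valuation of $R(u)$ has residue field $k(u)$. We compose it with the $u$-adic valuation of $k(u)$, and let $L$ be the henselisation of $R(u)$ for the resulting valuation of rank two. We denote by $\fo_L$ its valuation ring, whose residue field is $k$. The only ring strictly between $\fo_L$ and $L$ is a henselian valuation ring $\fo'_L$. Its value group is that of $R$, and its residue field $\ell$ is the henselisation of $k(u)$ at $u=0$.

The field $L$ has exactly two orderings, distinguished by the sign $\eps\in\{+,-\}$ of $u$. Let $L_\eps$ be the corresponding real closures. A finite extension of $L$ is either formally real or contains $\sqrt{-1}$, according to its residue field. Consequently, a zero-cycle of $X_L$ is a norm from $L(\sqrt{-1})$ if and only if the points with a formally real residue field appear in it with even multiplicities.

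An \emph{equivalence} is a triple $w=(T,\psi,\phi)$, where $T$ is a curve over $L$, $\psi:T\to X_L$ is a morphism, and $\phi$ is a rational function that is non-zero on each component of $T$. We add equivalences by taking disjoint unions. We set $\partial w=\psi_*\mathrm{div}(\phi)$, and we let $w_\eps$ be the semi-algebraic $1$-chain of $X(L_\eps)$ obtained by pushing forward the closure of $\{\phi>0\}\subseteq T(L_\eps)$. Its boundary consists of the $L_\eps$-points that appear in $\partial w$ with odd multiplicity. In particular, $w_+$ and $w_-$ are both cycles exactly when $\partial w$ is a norm. They then have classes in $H_1(X(L_\eps))=H_1(X(R))$.

\begin{thm}\label{th:surgery}
If $\partial w$ is a norm, then $[w_+]+[w_-]\in H_1^\alg(X(R))$.
\end{thm}

The proof takes up the rest of \S\ref{sec:surgery}. Replacing $X$ with $X\times\bP^3$, we assume that $\dim X\geq3$.

\subsection{Preparation}

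\begin{lem}\label{lem:prep}
In proving Theorem~\ref{th:surgery}, we may assume the following.
\begin{enumerate}[(i)]
\item The morphism $\phi:T\to\bP^1_L$ is finite, and \'etale above $0$ and $\infty$.
\item There are a curve $\Gamma$ over $R$, a finite morphism $\pi:\Gamma\to\bP^1_R$ to the $u$-line and a morphism $f:\Gamma\to X$ such that $D_0=\phi^{-1}(0)$ and $D_\infty=\phi^{-1}(\infty)$ are both isomorphic, over $X_L$, to $\Gamma\times_{\bP^1}\Spec L$.
\item One has $H^1(T,\psi^*T_X(-D_0-D_\infty))=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The field $L(\sqrt{-1})$ is a union of function fields of curves over $R(\sqrt{-1})$. By Proposition~\ref{prop:A0}, $-\partial w$ is therefore the boundary of an equivalence whose curve is defined over $L(\sqrt{-1})$, and thus has no real point. Adding it to $w$, we may assume that $\partial w=0$.

The components of $T$ on which $\phi$ is constant contribute algebraic classes to $[w_\eps]$, and we discard them. Let $e$ be an even common multiple of the orders of the zeros and poles of $\phi$. We replace $(T,\phi)$ with the normalisation of the cover $z^e=\phi$, endowed with the function $z$. This changes neither $\partial w$ nor $w_\eps$, and ensures (i).

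Above a closed point of $X_L$ with residue field $E$, the schemes $D_0$ and $D_\infty$ now have the same degree. If it is positive, we write them as $\Spec E[z]/(p)$ and $\Spec E[z]/(q)$ with $p$ and $q$ coprime. We then add to $T$ a copy of $\bP^1_E$, contracted to this point and endowed with the function $q/p$. After this, $D_0\simeq D_\infty$ over $X_L$. The morphism $D_0\to X_L$ descends to a finite extension of $R(u)$ contained in $L$. The descended scheme is the scheme of generic points of a curve $\Gamma$, endowed with morphisms $\pi$ and $f$, and $D_0$ is open and closed in $\Gamma\times_{\bP^1}\Spec L$. If $D'$ is its complement, we obtain (ii) by adding $D'\times\bP^1$ to $T$, mapped to $X$ through $D'$ and endowed with the second projection.

To ensure (iii), we attach teeth to the graph of $\psi$ in $T\times X$, at closed points $p$ of $T\setminus(D_0\cup D_\infty)$ whose residue fields contain $\sqrt{-1}$. These fields are henselian, hence large. Over a large field, any rational point of $X$ lies on a very free rational curve \cite{Kol99}, which one may take to be embedded and to have a general tangent direction. As in \cite[\S2]{GHS}, we obtain a comb over $L$ whose normal bundle, twisted by $-D_0-D_\infty$, is globally generated and has no $H^1$. It can be smoothed, with $D_0$ and $D_\infty$ kept fixed, over a smooth pointed affine curve $(S,b_0)$ over $L$. The other fibres are the graphs of morphisms $\psi_b$ that satisfy (iii). Together with $\psi$, they define a morphism to $X$ from the complement of the points $(p,b_0)$ in $T\times S$. As $L$ is henselian, there is $b\in S(L)\setminus\{b_0\}$ that can be joined to $b_0$ by a path in $S(L_\eps)$, for both values of $\eps$. Since the points $p$ are not real, $\psi_b$ and $\psi$ are homotopic on $T(L_\eps)$ relative to $D_0\cup D_\infty$. We may thus replace $\psi$ with $\psi_b$.
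\end{proof}

\subsection{Patching}

Let $\sR$ be the direct limit, as $r\to1$, of the rings of rigid analytic functions on the annuli $r<\|u\|<1$.

\begin{lem}\label{lem:germs}
The inclusion $R(u)\subset\sR$ extends to $L$. If $h\in L^*$, and if $t\in R$ has sign $\eps$ and $\|t\|<1$ is close enough to $1$, then the sign of $h(t)$ is that of $h$ in $L_\eps$.
\end{lem}

\begin{proof}
Let $\sR_0\subset\sR$ be the sum of $k$ and of the set of germs $h$ with $\|h\|<1$ at every point. This is a local ring, and it is henselian since Newton's method converges on each closed subannulus. It dominates $\fo_L\cap R(u)$, hence receives a local homomorphism from $\fo_L$. This proves the first assertion. For the second, write $h=cu^n(1+h')$ with $c\in R^*$ and $h'$ in the maximal ideal of $\fo_L$.
\end{proof}

By Lemma~\ref{lem:prep}~(iii), the point $\psi$ has a smooth affine neighbourhood $M$ in $\mathrm{Hom}(T,X_L)$, and restriction gives a surjection
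\begin{equation}\label{eq:onto}
T_\psi M\to H^0(D_0,f^*T_X)\oplus H^0(D_\infty,f^*T_X).
\end{equation}
We spread out $T$, $\psi$, $\phi$ and $M$ over an \'etale $R[u]$-algebra $\Lambda\subset L$, without changing the notation, in such a way that (i), (ii), the smoothness of $T$ and $M$, and the surjectivity of \eqref{eq:onto} persist. For $r$ close to $1$, the elements of $\Lambda$ are analytic functions on $r<\|u\|<1$. Each $t\in R$ in this annulus then defines a curve $T_t$ over $R$, and a $1$-cycle $w(t)$ of $X(R)$, the image of $\{0\leq\phi\leq\infty\}\subseteq T_t(R)$. By Hardt's theorem, the class of this cycle is constant on a constructible neighbourhood of each of the two points of $(\Spec\Lambda)_r$ defined by $L$. In view of Lemma~\ref{lem:germs}, we may therefore assume, after increasing $r$, that
\begin{equation}\label{eq:wt}
[w(t)]=[w_\eps],\qquad\text{where $\eps$ is the sign of $t$.}
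\end{equation}

Fix positive $t_1,t_2\in R$ with $r<\|t_1\|<\|t_2\|<1$. We cover $\bP^1$ by the affinoids
\[
B_1=\{\|u\|\leq\|t_1\|\},\quad A=\{\|t_1\|\leq\|u\|\leq\|t_2\|\},\quad B_2=\{\|u\|\geq\|t_2\|\},
\]
and we set $A_i=A\cap B_i$. For an integer $N\geq1$, let
\[
s=\Big(\frac{u^2}{t_1t_2}\Big)^N.
\]
This function is positive at the real points of $A$. As $N\to\infty$, it tends to $0$ on $A_1$ and to $\infty$ on $A_2$. Let $T_s$ be the finite flat cover of $A$ defined by the equation $\phi=s$ in the pull-back of $T$ to $A$. We are going to replace $\pi^{-1}(A)$ with $T_s$.

If $\sA$ is an affinoid algebra and $Y$ is a smooth $\sA$-scheme, affine or projective, then $Y(\sA)$ is a Banach manifold over $R$, with tangent space $H^0(\Spec\sA,y^*T_{Y/\sA})$ at $y$. Indeed, an affine neighbourhood of the section $y$ admits a morphism to the vector bundle $y^*T_{Y/\sA}$ that is \'etale along $y$, and Hensel's lemma turns it into a local coordinate. Morphisms of schemes and of affinoid algebras induce analytic maps.

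Let $U=\pi^{-1}(B_1)\sqcup\pi^{-1}(B_2)$ and $E=\pi^{-1}(A_1)\sqcup\pi^{-1}(A_2)$. Let $j_0:E\to T$ be given by $D_0$ above $A_1$ and by $D_\infty$ above $A_2$. As $\phi$ is \'etale above $0$ and $\infty$, each small enough $\sigma=(\sigma_1,\sigma_2)\in\sO(A_1)\times\sO(A_2)$ determines a unique $j_\sigma:E\to T$ over $\Lambda$, close to $j_0$, such that $\phi\circ j_\sigma$ equals $\sigma_1$ above $A_1$ and $1/\sigma_2$ above $A_2$. It depends analytically on $\sigma$. It identifies $\pi^{-1}(A_1)$ with $\{\phi=\sigma_1\}$ and $\pi^{-1}(A_2)$ with $\{\phi=1/\sigma_2\}$, being in each case a closed immersion between finite flat covers of the same degree.

\begin{lem}\label{lem:IFT}
For $\sigma$ small enough, there exist $f'\in X(\sO(U))$ and $\psi'\in M(\sO(A))$ such that
\begin{equation}\label{eq:patch}
f'|_E=\psi'\circ j_\sigma.
\end{equation}
They can be chosen so as to tend to $f$ and $\psi$ as $\sigma\to0$.
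\end{lem}

\begin{proof}
Equation \eqref{eq:patch} is an analytic equation with values in the Banach manifold $X(\sO(E))$, and $(f',\psi',\sigma)=(f,\psi,0)$ is a solution. Let $\mathscr F=\pi_*f^*T_X$. By the surjectivity of \eqref{eq:onto}, the cokernel of the partial derivative with respect to $(f',\psi')$ at this solution is
\[
\bigoplus_{i=1,2}\mathrm{Coker}\big(\mathscr F(B_i)\oplus\mathscr F(A)\to\mathscr F(A_i)\big).
\]
It vanishes by Tate's acyclicity theorem, since $B_i\cup A$ is a disc. The lemma follows by successive approximations, the open mapping theorem providing the necessary bound for the solutions of the linearised equation.
\end{proof}

We apply the lemma to $\sigma=(s|_{A_1},s^{-1}|_{A_2})$, with $N\gg0$. Gluing $U$ and $T_s$ by means of $j_\sigma$ yields a finite flat cover $\Gamma'$ of the analytic projective line. By \eqref{eq:patch}, the maps $f'$ and $\psi'$ define a morphism $f'':\Gamma'\to X$. By rigid GAGA (see \cite{FvdP}), both $\Gamma'$ and $f''$ are algebraic. The scheme $\Gamma'$ may be singular, but it is reduced, being flat over $\bP^1$ and \'etale above $A_1$. It thus defines a class $f''_*[\Gamma'(R)]\in H_1^\alg(X(R))$.

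\subsection{The class of the new curve}

In view of \eqref{eq:wt}, the next lemma completes the proof of Theorem~\ref{th:surgery}.

\begin{lem}
For $N\gg0$, one has $f''_*[\Gamma'(R)]=f_*[\Gamma(R)]+[w(t_2)]+[w(-t_2)]$.
\end{lem}

\begin{proof}
Let $J=[t_1,t_2]\cup[-t_2,-t_1]\subset A$, and let $J'\subset B_1\cup B_2$ be the closure of its complement in $\bP^1(R)$. By construction, $\Gamma'(R)$ is identified with $T_s(R)$ above $J$ and with $\Gamma(R)$ above $J'$.

These identifications are semi-algebraic. Indeed, they come from isomorphisms between generically \'etale algebraic covers, so that their coefficients are analytic functions which are algebraic over $R(u)$. Such a function $h$ is semi-algebraic on each of our four intervals, for the following reason. By Thom's lemma, $h(t)$ is singled out among the roots of its equation by the signs of finitely many analytic functions of $t$. By Weierstrass preparation, each of these is the product of a rational function and of a unit, and a unit has constant sign on the interval. The same remark applies to the elements of $\Lambda$.

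Embed $X(R)$ in an affine space and fix a semi-algebraic tubular neighbourhood. As $N\to\infty$, the map $f''$ becomes uniformly close to $f$ above $J'$ and to $\psi$ above $J$. Hence $f''_*[\Gamma'(R)]$ is the class of
\begin{equation}\label{eq:cycle}
f_*\big(\Gamma(R)|_{J'}\big)+\psi_*\big(T_s(R)|_J\big)+\gamma,
\end{equation}
where $\gamma$ is any sum of short enough paths joining the endpoints that correspond under $j_\sigma$. We take for $\gamma$ the image by $\psi$ of the arcs $\{0\leq\phi\leq s\}$ of $T_{\pm t_1}(R)$ and of the arcs $\{s\leq\phi\leq\infty\}$ of $T_{\pm t_2}(R)$. These shrink to points as $N\to\infty$.

The subset $\{0\leq\phi\leq s\}$ of the surface $T(R)|_J$ is a $2$-chain. Its boundary is the sum of $D_0(R)|_J=\Gamma(R)|_J$, of $T_s(R)|_J$, and of the chains $\{0\leq\phi\leq s\}$ in the four fibres above $\pm t_1$ and $\pm t_2$. Adding the image of this boundary to \eqref{eq:cycle}, we obtain $f_*\Gamma(R)+w(t_2)+w(-t_2)$.
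\end{proof}

\section{Extending double covers}\label{sec:covers}

We now prove the main theorem, in the following form.

\begin{thm}\label{th:main}
Let $X$ be a smooth, projective and rationally connected variety over $R$, with a polystable model $\sX$. Any class in $H^1(X(R))$ that is orthogonal to $H_1^\alg(X(R))$ comes from a class in $H^1(\sX_k(k))$ that is orthogonal to $H_1^\alg(\sX_k(k))$. Consequently,
\[
H_1^\alg(X(R))=\spe^{-1}\big(H_1^\alg(\sX_k(k))\big).
\]
\end{thm}

The second assertion follows from the first by duality and by Proposition~\ref{prop:easy}. To prove the first, we may replace $R$ with its completion, which is real closed and has the same residue field. We fix, for the whole of \S\ref{sec:covers}, a double cover $\beta$ of $X_r$ whose class is orthogonal to $H_1^\alg(X(R))$.

\subsection{Local symbols}

Let $V$ be the group of zero-cycles of $X_L$ modulo norms. For $z\in V$, let $\beta(z)$ be the sum of the $\bZ/2\bZ$-torsors $\beta_p$, where $p$ ranges over the $L_+$-points and the $L_-$-points that appear in $z$ with odd multiplicity. We have $\beta(z+z')=\beta(z)+\beta(z')$ canonically. If $w$ is an equivalence, parallel transport along $w_+$ and $w_-$ defines an element $\int_w\in\beta(\partial w)$.

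A point $P\in X(L)$ determines two points $P_+,P_-\in X_r$, and an element of $\beta(P)$ is a bijection $\beta_{P_+}\to\beta_{P_-}$. If $P\in X(R)$, then $P_+=P_-$.

\begin{prop}\label{prop:symbols}
There exist elements $\tau(z)\in\beta(z)$, additive in $z\in V$, such that $\tau(\partial w)=\int_w$ for all equivalences $w$, and $\tau(P)=\mathrm{id}$ for all $P\in X(R)$.
\end{prop}

\begin{proof}
The pairs $(z,e)$ with $e\in\beta(z)$ form a vector space over $\bZ/2\bZ$, which is an extension of $V$ by $\bZ/2\bZ$. We need to show that the subspace spanned by the pairs $(\partial w,\int_w)$ and $(P,\mathrm{id})$ does not contain $(0,1)$.

Suppose that $\partial w=\sum P_i$ in $V$, with $P_i\in X(R)$. Then $\sum P_i$ vanishes in $H_0(X(L_+))=H_0(X(R))$, and so bounds a semi-algebraic $1$-chain of $X(R)$. This chain is a sum of images of arcs drawn on curves. By Fact~\ref{fact:witt}, it comes from an equivalence $w'$ defined over $R$. As $w'_+$ and $w'_-$ are two copies of the same chain, we have $(\partial w',\int_{w'})=\sum(P_i,\mathrm{id})$. Replacing $w$ with $w+w'$, we are reduced to showing that $\int_w=0$ when $\partial w$ is a norm. In this case, $\int_w$ is the value of $\beta$ on $[w_+]+[w_-]$, which vanishes by Theorem~\ref{th:surgery}.
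\end{proof}

We fix such a $\tau$. Rational connectedness will not be used again in this section.

\subsection{Cutting out chains}

To exploit Proposition~\ref{prop:symbols}, we need equivalences with prescribed chains. A \emph{four-element fan} of a field $K$ is a set of four orderings such that each element of $K^*$ is positive at an even number of them. We use two classical theorems.

The \emph{representation theorem} \cite{BB,Mar} states that an open and closed set of orderings of $K$ has the form $\{\phi>0\}$, with $\phi\in K^*$, as soon as it meets each four-element fan in an even number of elements. Br\"ocker's \emph{trivialisation theorem} (see \cite{Lam}) states that for any fan, there is a valuation of $K$ that is compatible with all of its orderings, and on whose residue field they induce at most two orderings.

\begin{lem}\label{lem:fans}
Let $(T,\psi,\phi)$ be an equivalence and let $h$ be a rational function on $T$. Assume that no point of $T(L_+)$ or of $T(L_-)$ satisfies both $\phi>0$ and $1\leq|h|\leq1/|u|$. Then there is an equivalence $w$ such that, for both $\eps$, the chain $w_\eps$ is the image by $\psi$ of the closure of $\{\phi>0,\ |h|<1\}$.
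\end{lem}

\begin{proof}
We may assume that $T$ is connected. Let $K=L(T)$ and let $\Phi$ be a four-element fan of $K$. We claim that some valuation $v$ of $K$ with $v(u)>0$ is compatible with the orderings in $\Phi$.

Let $v$ be given by the trivialisation theorem. Its value group is not $2$-divisible, by the Baer--Krull theorem. Its ring meets $L$ in a convex subring, which is comparable with $\fo_L$. If this subring is contained in $\fo_L$, then $v(u)>0$. Otherwise, it equals $\fo'_L$ or $L$, and its value group is divisible. By Abhyankar's inequality, the residue field of $v$ is then algebraic over $\ell$ or over $L$, respectively. The valuation induced by $\fo_L$ therefore extends to a henselian valuation of this residue field, which is compatible with all of its orderings. Composing $v$ with it proves the claim.

By the Artin--Lang theorem, no ordering of $K$ satisfies both $\phi>0$ and $1\leq|h|\leq1/|u|$. If $|h|<1$ at some ordering in $\Phi$, then $v(h)\geq0$, so that $|h|<1/|u|$ at all four. In this case, $\{\phi>0,\ |h|<1\}$ meets $\Phi$ in the same set as $\{\phi>0\}$. In the opposite case, it does not meet $\Phi$. The representation theorem therefore applies.
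\end{proof}

\subsection{A reciprocity law}

Let $Z$ be a connected curve over $k$. Let $\sZ$ be a smooth affine $\fo$-scheme of relative dimension $1$ whose special fibre is a dense open subset $Z^0\subset Z$, and let $f:\sZ\to\sX$ be a morphism over $\fo$. By Lemma~\ref{lem:extension}, $f^*\beta$ extends to a double cover $\beta_\sZ$ of $\sZ_r$.

We call $g\in\sO(\sZ)$ \emph{admissible} if its reduction $\bar g\in k(Z)^*$ has no pole and only simple zeros on $Z(k)$, and if the set $\Sigma$ of these zeros contains $Z(k)\setminus Z^0(k)$. Admissible functions exist after removing non-real points from $Z^0$. One can moreover require $\bar g$ to vanish at finitely many given real points, and to be positive on a prescribed side of each. Indeed, it suffices to take a general function subject to these conditions and with poles along a large non-real divisor.

For $z\in\Sigma$, the function $\bar g$ identifies the henselisation of $k(Z)$ at $z$ with $\ell$. The resulting point of $Z^0(\ell)$ lifts to a unique $Q_z\in\sZ(\fo'_L)$ such that $g(Q_z)=u$. Its two orderings specialise to the two half-branches $z_+$ and $z_-$ of $Z(k)$ at $z$, where $\bar g$ has sign $\eps$ on $z_\eps$. Thus $\tau(f(Q_z))$ identifies the fibres of $\beta_\sZ$ at $z_+$ and at $z_-$.

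\begin{prop}\label{prop:reciprocity}
The double cover of $Z(k)$ obtained from $\beta_\sZ|_{Z(k)\setminus\Sigma}$ by gluing at each $z\in\Sigma$ by means of $\tau(f(Q_z))$ vanishes on $[Z(k)]$.
\end{prop}

\begin{proof}
Let $\fo'_\eps$ be the convex hull of $\fo'_L$ in $L_\eps$. Its residue field $\ell_\eps$ is a real closure of $\ell$. Set
\[
A_\eps=\{\bar g/u\geq1\}\subseteq Z(\ell_\eps),\qquad S_\eps=\{g/u\geq1\}\subseteq\sZ(\fo'_\eps).
\]
The set $A_\eps$ consists of the arcs and circles on which $\bar g$ has sign $\eps$, the arcs being truncated at the points $z_\eps$. It is a closed and bounded subset of $Z^0(\ell_\eps)$.

Let $y_1,\dots,y_l$ generate the $\fo$-algebra $\sO(\sZ)$, and let $h=u^n(1+\sum y_i^2)$, where $n$ is so large that $|h|\leq|u|$ on $A_\eps$. A point of $\sZ(L_\eps)$ with $g/u\geq1$ and $|h|\leq1/|u|$ has its coordinates in $\fo'_\eps$, and so lies in $S_\eps$. Conversely, the points of $S_\eps$ reduce to $A_\eps$, and so satisfy $|h|<1$. We can therefore apply Lemma~\ref{lem:fans} to the smooth completion of $\sZ_L$, with $\phi=g/u-1$. We obtain an equivalence $w$ such that $w_\eps=f_*S_\eps$. The boundary of $S_\eps$, where $g=u$, consists of the points $Q_z$. Hence $\partial w=\sum f(Q_z)$ in $V$, and
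\begin{equation}\label{eq:rec}
\sum_{z\in\Sigma}\tau(f(Q_z))=\int_w.
\end{equation}

It remains to see that parallel transport in $\beta_\sZ$ along $S_\eps$ agrees with parallel transport along $A_\eps$, since \eqref{eq:rec} then becomes the assertion to be proved. Let us cut $A_\eps$ into closed arcs, on each of which some element of $\sO(\sZ)$ is an \'etale coordinate, and let us lift the points of subdivision to $S_\eps$. By Hensel's lemma, they cut $S_\eps$ into arcs parametrised by the same coordinates, one above each arc of $A_\eps$. The closure of such an arc in $(\sZ\otimes\fo'_\eps)_r$ has all of its closed points in the arc below it. By Fact~\ref{fact:CC}, the cover $\beta_\sZ$ is trivial on this closure, as required.
\end{proof}

\subsection{The gluing data}

We fix a chart $\sU\to\sY$. By Lemmas~\ref{lem:extension} and~\ref{lem:orthant}, the restriction of $\beta$ to the generic fibre of $\sU_s$ extends uniquely to a double cover $\beta_s$ of $\sU_s$. We have to glue these covers.

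We say that $P\in\sU(\fo_L)$ has \emph{type} $(x,s,s')$ if it reduces to $x\in\sU(k)$, if $P_+\in\sU_s$ and if $P_-\in\sU_{s'}$. As $P_+$ and $P_-$ specialise to $x$, we can then view $\tau(P)$ as a bijection $(\beta_s)_x\to(\beta_{s'})_x$.

Points of type $(x,s,s')$ exist whenever $x\in\sU_s\cap\sU_{s'}$. By Hensel's lemma, it is enough to construct them in $\sY$. Let $I'_j\neq\varnothing$ be the set of $i\in I_j$ such that $x_i(x)=0$. For $i$ outside the sets $I_j'$, we give $x_i$ the value $x_i(x)$. For $i\in I'_j$, we give it the value $s_ic_iu^{n_i}$. Here the $c_i\in\fm$ are positive and are chosen so that the equations of $\sY$ hold, and the integers $n_i$ have sum zero over each $I'_j$ and are odd exactly when $s_i\neq s_i'$. If $s=s'$, we can take $n_i=0$, so that $P\in X(R)$.

\begin{lem}\label{lem:type}
The bijection $\tau(P):(\beta_s)_x\to(\beta_{s'})_x$ only depends on the type of $P$.
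\end{lem}

\begin{proof}
Let $P\neq P'$ have type $(x,s,s')$. The ratios $q_i=x_i(P')/x_i(P)$, for $i\in I_j$, are positive for both orderings of $L$, and their product is $1$. If they are not all equal to $1$, choose $i,i'\in I_j$ with $q_i>1>q_{i'}$ in $L_+$. Multiply $x_i(P)$ by $\min(q_i,1/q_{i'})$ and divide $x_{i'}(P)$ by the same element. The new coordinates lie between those of $P$ and of $P'$. They therefore define a point of the same type, which shares one more coordinate with $P'$. By induction, we may assume that $P$ and $P'$ differ only in one coordinate $x_i$ with $i\notin I$, or only in two coordinates $x_i,x_{i'}$ with $i,i'\in I_j$.

Let $\Delta\subseteq\sY_L$ be the line or the hyperbola obtained by letting these coordinates vary. Let $T$ be the smooth completion of its inverse image in $\sU_L$, and let
\[
\phi=(x_i-x_i(P))(x_i(P')-x_i).
\]
All points of the segment $\{\phi\geq0\}\subset\Delta(L_\eps)$ have the same signs and the same reduction in $\sY(k)$. Above each of them lies exactly one point of $T(L_\eps)$ that reduces to $x$.

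We may assume that $\sU$ is affine. Let $\rho=\sum y_l^2$, where the $y_l$ generate the $\fo$-algebra $\sO(\sU)$ and vanish at $x$. As $\sU\to\sY$ has finite fibres, there is a positive $\delta\in k$ such that $\rho>\delta$ at all other points of $\sU(L_\eps)$ above the segment. The points that reduce to $x$ are therefore cut out by $\rho<\delta$, and they form a closed semi-algebraic arc $\gamma_\eps$ joining $P$ to $P'$. The maximum of $\rho$ on $\gamma_\eps$ has positive valuation. For $n\gg0$, the function $h=\rho^n/u^2$ thus satisfies $|h|<1$ on $\gamma_\eps$, and $|h|>1/|u|$ at the other points above the segment.

Lemma~\ref{lem:fans} now provides an equivalence $w$ with $w_\eps=\gamma_\eps$. Hence $\tau(P)+\tau(P')=\int_w$. The arcs $\gamma_+$ and $\gamma_-$ are contained in every neighbourhood of $x$ in $\sU_s$ and in $\sU_{s'}$, respectively. Parallel transport along them is therefore compatible with specialisation to $x$, and the lemma follows.
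\end{proof}

We denote this bijection by $\theta_x(s,s')$. By Proposition~\ref{prop:symbols}, we have $\theta_x(s,s)=\mathrm{id}$. To study it further, we apply the reciprocity law to the following lifts.

\begin{lem}\label{lem:lift}
Let $e:Z\to\sX_k$ be a morphism from a connected curve, whose image meets $\sU$. Let $(\xi_i)_{i\in I}$ be elements of $k(Z)^*$ such that $\prod_{i\in I_j}\xi_i=1$ for all $j$, and $\xi_i=e^*x_i$ whenever $e^*x_i\neq0$. Then the restriction of $e$ to some dense open subset $Z^0$ lifts to a morphism $f:\sZ\to\sU$, with $\sZ$ as above, such that each $f^*x_i$ for $i\in I$ is the product of a positive constant and of a unit lifting $\xi_i$.
\end{lem}

\begin{proof}
Lift a small affine open subset of $Z$ to a smooth affine $\fo$-scheme $\sZ$, in such a way that the $\xi_i$ lift to units $\tilde\xi_i$ with $\prod_{I_j}\tilde\xi_i=1$. Let $n_j\geq1$ be the number of $i\in I_j$ with $e^*x_i=0$. We send $x_i$ to $a_j^{1/n_j}\tilde\xi_i$ for these indices, to $\tilde\xi_i$ for the other $i\in I$, and to any lift of $e^*x_i$ for $i\notin I$. This defines a morphism $\sZ\to\sY$. It remains to replace $\sZ$ with a suitable affine open subset of $\sZ\times_\sY\sU$.
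\end{proof}

\begin{cor}\label{cor:circle}
In the situation of Lemma~\ref{lem:lift}, assume that $e(Z(k))\subseteq\sU$. Let $\Sigma_0\subset Z(k)$ be a finite set outside of which the sign vector $s$ of $(\xi_i)$ does not jump, and choose a side $z_+$ at each $z\in\Sigma_0$. Then the double cover of $Z(k)$ obtained from the covers $e^*\beta_s$ by gluing with $\theta_{e(z)}(s(z_+),s(z_-))$ at each $z\in\Sigma_0$ vanishes on $[Z(k)]$.
\end{cor}

\begin{proof}
Apply Proposition~\ref{prop:reciprocity}, with $\bar g$ vanishing on $\Sigma_0$ and positive on the chosen sides. On the open and closed subset of $\sZ_r$ where $(\tilde\xi_i)$ has sign $s$, we have $\beta_\sZ=f^*\beta_s$, by uniqueness. The point $f(Q_z)$ has type $(e(z),s(z_+),s(z_-))$. At the points of $\Sigma\setminus\Sigma_0$, the gluing is therefore the identity.
\end{proof}

\begin{lem}\label{lem:cocycle}
The bijections $\theta_x(s,s')$ satisfy the cocycle condition. They come from isomorphisms $\beta_s\simeq\beta_{s'}$ over $\sU_s\cap\sU_{s'}$.
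\end{lem}

\begin{proof}
Let $x\in\sU(k)$ lie in $\sU_s\cap\sU_{s'}\cap\sU_{s''}$. Let $e:\bP^1\to\{x\}$ be the constant map, and cut $\bP^1(k)$ into three arcs. We can choose the $\xi_i$ of Lemma~\ref{lem:lift} so that their sign vectors on these arcs are $s$, $s'$ and $s''$. Indeed, the $\xi_i$ with $x_i(x)\neq0$ automatically have the correct signs. In each $I_j$, we choose all but one of the others by Fact~\ref{fact:witt}, and the last one is determined by $\prod\xi_i=1$. Corollary~\ref{cor:circle} then gives
\[
\theta_x(s'',s)\circ\theta_x(s',s'')\circ\theta_x(s,s')=\mathrm{id}.
\]
As $\theta_x(s,s)=\mathrm{id}$, this implies the cocycle condition.

Let now $s\neq s'$. We must show that $x\mapsto\theta_x(s,s')$ is invariant under parallel transport along semi-algebraic paths in the set of $k$-points of $\sU_s\cap\sU_{s'}$. After subdividing, we may assume that the path is the image of a closed arc in the real locus of a connected curve $Z_1\to\sX_k$. By Fact~\ref{fact:witt}, there is a double cover $Z\to Z_1$ such that $Z(k)$ is a circle formed by two copies of this arc. As before, we can choose the $\xi_i$ with sign vector $s$ on one copy and $s'$ on the other. Corollary~\ref{cor:circle}, applied with $\Sigma_0$ consisting of the two endpoints, gives the desired invariance.
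\end{proof}

\subsection{End of the proof of Theorem~\ref{th:main}}

Double covers can be glued along a finite closed covering. By Lemma~\ref{lem:cocycle}, the $\beta_s$ therefore define a double cover $\tilde\beta$ of $\sU_r$ that extends $\beta$ and has the following property.
\begin{enumerate}
\item[$(*)$] For any $P\in\sU(\fo_L)$, with reduction $x$, the bijection $\tau(P)$ is the composition $\beta_{P_+}\simeq\tilde\beta_x\simeq\beta_{P_-}$.
\end{enumerate}
An extension satisfying $(*)$ is unique up to a unique isomorphism. Indeed, its restriction to $\sU_s$ must be $\beta_s$, and $(*)$ determines the gluing. As any open subset of a chart is a chart, the covers attached to the various charts glue to a double cover $\tilde\beta$ of $\sX_r$.

Finally, let $e:Z\to\sX_k$ be a morphism from a connected curve with $Z(k)\neq\varnothing$. Its image meets a chart. We lift it by Lemma~\ref{lem:lift}, with any choice of the $\xi_i$, and we pick an admissible function. Then $\beta_\sZ=f^*\tilde\beta$. By $(*)$, the double cover that appears in Proposition~\ref{prop:reciprocity} is $e^*\tilde\beta$. Hence $\tilde\beta$ vanishes on $e_*[Z(k)]$, and Theorem~\ref{th:main} is proved.\qed

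\section{Applications and examples}\label{sec:applications}

\subsection{Curves of bounded degree}

Let $\fX\to B$ be a semistable degeneration with rationally connected generic fibre, endowed with a relatively ample line bundle. As in the introduction, $R$ is the real closure of $\bR(B)$ for the ordering $t\to0^+$, and $X=\fX\times_B\Spec R$. The convex hull $\fo$ of $\bR$ has rank one and residue field $\bR$, and $\fX\times_B\Spec\fo$ is a polystable model of $X$.

\begin{thm}\label{th:degree}
Let $\alpha\in H_1(X(R))$. For $0<t\ll1$, let $d(t)$ be the infimum of the degrees of the real algebraic curves in $\fX_t$, possibly singular or reducible, that represent $\alpha$. If $\spe(\alpha)$ is algebraic, then $d(t)$ is bounded as $t\to0^+$. Otherwise, $d(t)\to\infty$.
\end{thm}

\begin{proof}
The curves of degree at most $d$ in the fibres form a bounded family. By Hardt's theorem, $\{t:d(t)\leq d\}$ is semi-algebraic. It thus either contains an interval $(0,t_0)$ or is disjoint from one. By the Tarski--Seidenberg principle, the first case occurs exactly when $\alpha$ is represented by a curve of degree at most $d$ on $X$ (compare \cite[\S9]{BW2}). We conclude by Theorem~\ref{th:main}.
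\end{proof}

The answer is sometimes purely combinatorial. Let $\Delta$ be the complex with one $p$-simplex for each connected component of each set $(D_{i_0}\cap\dots\cap D_{i_p})(\bR)$, for $i_0<\dots<i_p$. The Mayer--Vietoris spectral sequence yields an exact sequence
\[
\bigoplus_iH_1(D_i(\bR))\to H_1(\fX_0(\bR))\to H_1(\Delta)\to0.
\]

\begin{cor}
Assume that $\Def(D_i)=0$ for all $i$. Then $\Def(X)$ is the image of $H_1(X(R))\to H_1(\Delta)$. If moreover every irreducible component of every intersection $D_{i_0}\cap\dots\cap D_{i_p}$, $p\geq0$, has a nonempty connected real locus, then $\Def(X)=0$.
\end{cor}

\begin{proof}
The group $H_1^\alg(\fX_0(\bR))$ is the sum of the images of the groups $H_1^\alg(D_i(\bR))$. The first assertion thus follows from Theorem~\ref{th:main}. Under the additional hypothesis, $\Delta$ is the dual complex of $\fX_0\otimes\bC$, which is contractible because the general fibre is rationally connected \cite[Theorem~4]{dFKX}.
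\end{proof}

\subsection{Threefolds}

We keep the same notation.

\begin{thm}\label{th:threefolds}
Assume that $\dim X=3$ and that $X(R)\neq\varnothing$. Then
\[
H^3_\nr(X,\bQ/\bZ(2))_0\simeq\Def(X)\simeq\operatorname{Im}\Big(H_1(X(R))\to H_1(\fX_0(\bR))\Big/\sum_i\operatorname{Im}H_1^{\Hdg}(D_i(\bR))\Big).
\]
\end{thm}

\begin{proof}
By \cite[Proposition~3.14]{BW1} and Voisin's theorem \cite{Voi}, $\Def(X)$ is the defect of the real integral Hodge conjecture for $1$-cycles on $X$. The first isomorphism is therefore \cite[Proposition~5.2]{BW1}. The $D_i$ that have a real point are smooth and geometrically irreducible threefolds. They are geometrically uniruled, as components of a degeneration of uniruled varieties (see \cite[Chapter~IV, \S1]{Kol96}). By \cite{Wu}, such threefolds over $\bR$ satisfy the real integral Hodge conjecture for $1$-cycles, so that $H_1^\alg(D_i(\bR))=H_1^{\Hdg}(D_i(\bR))$. The second isomorphism now follows from Theorem~\ref{th:main}.
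\end{proof}

\subsection{Zero-cycles of degree one}

We return to an arbitrary pair $(R,\fo)$. Let $Y$ be a smooth, projective and rationally connected variety over $R(t)$. By Proposition~\ref{prop:models}, it is birational to the generic fibre of a morphism $X\to\bP^1_R$, where $X$ is smooth and projective and has a polystable model.

\begin{cor}
The variety $Y$ has a zero-cycle of degree $1$ if and only if there is a class in $H_1(X(R))$ that maps to $[\bP^1(R)]$ and whose specialisation is algebraic.
\end{cor}

\begin{proof}
By \cite{GHS}, $X$ is rationally connected and $Y$ has a point over $R(\sqrt{-1})(t)$. Thus $Y$ has a zero-cycle of degree $1$ if and only if some curve $\Gamma\to X$ has odd degree over $\bP^1$. The latter condition means that $[\Gamma(R)]$ maps to $[\bP^1(R)]$, and Theorem~\ref{th:main} applies.
\end{proof}

\subsection{All defects occur}

The last theorem shows that the failures of the real integral Hodge conjecture discovered in \cite[\S9]{BW2} are instances of a general phenomenon.

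\begin{thm}\label{th:universal}
For any smooth projective variety $Y$ over $k$, there is a smooth, projective and geometrically rational variety $X$ over $R$ such that $\Def(X)\simeq\Def(Y)$.
\end{thm}

\begin{proof}
Embed $Y$ in $\bP^n_k$ with positive codimension. Let $\Omega\subset\bP^n_k$ be the complement of the quadric $\sum x_i^2=0$, and let $f_1,\dots,f_m\in\sO(\Omega)$ generate the ideal of $Y\cap\Omega$. Fix a non-zero $a\in\fm$. The subvariety $W\subset\Omega_R\times\bA^2$ defined by
\[
f_1^2+\dots+f_m^2+y^2+z^2=a^2
\]
is geometrically rational. Adjoining the functions $f_i/a$, $y/a$ and $z/a$ to $\sO(\Omega)\otimes_k\fo$ defines a smooth $\fo$-scheme, whose special fibre is the normal bundle of $(Y\cap\Omega)\times\{0\}$ in $\Omega\times\bA^2$. The equation
\[
\sum(f_i/a)^2+(y/a)^2+(z/a)^2=1
\]
cuts out in it a flat affine scheme $\sW$ with generic fibre $W$, which is smooth over $\fo$ at the $k$-points of its special fibre.

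Embed $\sW$ in an affine space by means of these functions and of the functions $x_ix_j/\sum x_l^2$, for all ordered pairs $(i,j)$. The sum of the squares of all coordinates is $2$. Hence the projective closure of $\sW$ has no real point at infinity, in either fibre. After a blowing-up that does not affect the real points, we obtain a model $\sX$, with smooth generic fibre $X$, which is smooth along $\sX_k(k)=\sW_k(k)$. It is polystable, and $\spe$ is bijective by Lemma~\ref{lem:extension}. Theorem~\ref{th:main} gives $\Def(X)\simeq\Def(\sX_k)$.

Finally, $\sX_k(k)\to Y(k)$ is a bundle of spheres of dimension at least $2$, and so induces an isomorphism on $H_1$. Both this projection and the section $y/a=1$, $f_i/a=z/a=0$ are rational maps defined at all real points. They therefore preserve algebraic classes, so that $\Def(\sX_k)\simeq\Def(Y)$.
\end{proof}

\end{document}
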